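\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Failure of ACC in characteristic $p$]{Wild cyclic quotients and the failure of ACC for minimal log discrepancies in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
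\maketitle

\section{Introduction}

\subsection{Minimal log discrepancies in characteristic $p$}
Let $k$ be an algebraically closed field, and let $Y$ be a normal variety over $k$ with $K_Y$ $\QQ$-Cartier. A prime divisor $E$ on a normal birational model $Y'\to Y$ gives a divisorial valuation $v=\ord_E$, whose log discrepancy is
$$a(v)\ =\ 1+\ord_E(K_{Y'/Y}).$$
The \emph{minimal log discrepancy} $\mld_o(Y)$ at a closed point $o$ is the infimum of $a(v)$ over all $v$ with center $o$. For a Cartier divisor $H$, one defines $\mld_o(Y,H)$ in the same way from $a(v)-v(H)$. We follow \cite{Kollar} for the rest of the terminology.

There are two central conjectures on this invariant. Shokurov's \emph{ACC conjecture} \cite{Sho88} predicts, already with no boundary, that in a fixed dimension there is no infinite strictly increasing sequence of minimal log discrepancies. Ambro's \emph{LSC conjecture} \cite{Ambro} predicts that $o\mapsto\mld_o(Y)$ is lower semicontinuous on closed points. Shokurov showed that their versions for pairs together imply termination of flips \cite{Sho04}. They have two companions. Shokurov's \emph{index conjecture} (see \cite{Kawakita}) bounds the Cartier index of $K_Y$ at $o$ in terms of $\dim Y$ and $\mld_o(Y)$. \emph{Precise inversion of adjunction} says that $\mld_o(Y,H)$ can be computed on the normalization of $H$.

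These conjectures have mostly been studied in characteristic $0$. There ACC is known in cases including surfaces \cite{Alexeev}, toric varieties \cite{Borisov} and terminal threefolds \cite{HLL}. A proof of LSC was recently given by Landi \cite{Landi}, and LSC implies precise inversion of adjunction for dlt pairs \cite{LSC-PIA}. Nakamura and Shibata proved the index conjecture for quotient singularities \cite{NS-index}. They also found counterexamples to the two companion conjectures \cite{NS-PIA,NS-nonklt}, both of which depend on singularities that are not log terminal. In characteristic $p>0$, Ishii proved ACC for pairs on a smooth surface \cite{Ishii}, and Shibata proved LSC for pairs on a smooth variety \cite{Shibata}.

We show that \emph{all four conjectures are false in every positive characteristic}. The counterexamples are $\QQ$-factorial terminal varieties, obtained as quotients of smooth varieties by cyclic groups, and they exist in every dimension $d\geq 2p+5$.

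The main result (Theorem \ref{Th:ACC}) is that the minimal log discrepancies of $d$-dimensional terminal singularities are \emph{dense} in the interval
$$\Big[\,p+2+\frac{d-6}{p}\,,\ \ d-p-1\,\Big],$$
and that a dense set of these values is attained with unbounded index. The same varieties violate lower semicontinuity (Theorem \ref{Th:LSC}) and precise inversion of adjunction for plt pairs (Theorem \ref{Th:PIA}). All of this follows from one exact formula, Proposition \ref{Prop:formula}, whose proof is elementary and does not assume resolution of singularities. The examples depend on wild ramification, and say nothing about ACC in characteristic $0$.

\subsection{Attributions}
Yasuda computed the minimal discrepancies of quotients by \emph{linear} actions of $\ZZ/p$ \cite{Yasuda}. His criterion shows that, for Jordan blocks of size two, $p-1$ blocks is the threshold for log canonicity, and this dictates the number of translated variables below. Non-linear wild actions were used by Totaro \cite{Totaro} to construct terminal singularities that are not Cohen--Macaulay. The observation that a special member of a family of quotients can have too large a minimal log discrepancy, because it lacks certain twisted arcs, underlies the example of Nakamura and Shibata \cite{NS-PIA}. Lemma \ref{Lem:log} is a standard argument with logarithmic forms. Apart from basic toric geometry, the proofs are self-contained.

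\section{Log discrepancies of a wild cyclic quotient}

From now on $k$ is algebraically closed of characteristic $p>0$.

\subsection{Logarithmic forms}
Let $X$ be a smooth affine variety of dimension $d$ with a nowhere vanishing $d$-form $\omega$. Let $G$ be a finite group acting on $X$, freely outside a closed subset of codimension at least $2$. Then $Y=X/G$ is normal and $\QQ$-factorial. Write $K=k(Y)$ and $L=k(X)$.

A divisorial valuation $v$ of $K$ will always have value group $\ZZ$. We choose an extension of it to a $\QQ$-valued valuation of $L$, and denote the extension by $v$ as well. Thus \emph{invariant functions have integer values}. If $v$ has a center on $Y$, then it has one on $X$, since $X\to Y$ is finite.

Suppose $K=k(\xi_1,\ldots,\xi_d)$. We call $v$ \emph{monomial} in the $\xi_i$ if the value of a polynomial in the $\xi_i$ is the least value of its monomials. Every primitive vector $(v(\xi_1),\ldots,v(\xi_d))\in\ZZ^d$ defines a monomial divisorial valuation.

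\begin{lemma}\label{Lem:log}
Suppose $K=k(\xi_1,\ldots,\xi_d)$, and write
$$\omega\ =\ h\,\Omega,\qquad \Omega=\frac{d\xi_1}{\xi_1}\wedge\cdots\wedge\frac{d\xi_d}{\xi_d},\qquad h\in L.$$
Then $a(v)\geq v(h)$ for every divisorial valuation $v$ with a center on $Y$. Equality holds if $v$ is monomial in the $\xi_i$.
\end{lemma}

{\bf Proof.} The form
$$\bigotimes_{\gamma\in G}\gamma^*\omega\ =\ \Big(\prod_{\gamma\in G}\gamma h\Big)\,\Omega^{\otimes|G|}$$
is an invariant generator of $\mathcal O_X(|G|K_X)$. Since $X\to Y$ is \'etale in codimension $1$, it generates $\mathcal O_Y(|G|K_Y)$. Each ratio $\gamma h/h=\gamma^*\omega/\omega$ is a unit on $X$, so $v(\gamma h)=v(h)$. For $v=\ord_E$ we therefore have
$$a(v)\ =\ v(h)+1+\ord_E\Omega .$$
The model containing $E$ is smooth at the generic point of $E$. If $\pi$ is a uniformizer there, then $d\xi_i/\xi_i$ is the sum of $v(\xi_i)\,d\pi/\pi$ and a regular form. Hence $\ord_E\Omega\geq-1$. If $v$ is monomial, a monomial change of variables identifies $E$ with $\{0\}\times\GG_m^{d-1}\subset\bbA^1\times\GG_m^{d-1}$ and changes $\Omega$ by a sign. In that case $\ord_E\Omega=-1$. \qed

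\subsection{The action}
Fix positive integers $n,m,N$ with $m$ prime to $p$, and set $d=2p+n+4$. On $\bbA^d$ take coordinates
$$s,\quad y,\quad t_1,\ldots,t_n,\quad x_1,\ldots,x_p,\quad u_1,\ldots,u_{p-1},\quad r_1,r_2,r_3,$$
and put
$$u_p\ =\ r_1^m .$$
Let $X\subset\bbA^d$ be the open set where $\prod_{i\in\FF_p}(1+is^Ny)\neq0$, and let $\omega$ be the standard volume form. Define $\sigma$ by
$$\sigma x_i=x_i+u_i,\qquad \sigma y=\frac{y}{1+s^Ny},\qquad \sigma t_i=(1+s^Ny)\,t_i,$$
with the other coordinates fixed. The formulas for $\sigma^l$ are obtained by replacing $u_i$ and $s^N$ with $lu_i$ and $ls^N$. So $\sigma$ is an automorphism of $X$ of order $p$. Let $\zeta\in\bmu_m$ act by
$$(r_1,r_2,r_3)\ \mapsto\ (\zeta r_1,\ \zeta r_2,\ \zeta^{-1}r_3),$$
with the other coordinates fixed. This fixes $u_p$ and commutes with $\sigma$. We obtain an action of the cyclic group $G=\langle\sigma\rangle\times\bmu_m$ of order $pm$.

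\begin{definition}
Set $Y=Y(n,m,N)=X/G$. For $c\in k$, let $o_c\in X$ be the point where $s=c$ and all other coordinates vanish. It is fixed by $G$, and we denote its image in $Y$ by $o_c$ as well.
\end{definition}

The set of fixed points of $\sigma$ is
$$F\ =\ \{u_1=\cdots=u_p=0,\ \ sy=0\},$$
of codimension $p+1$. The fixed locus of a nontrivial element of $\bmu_m$ has codimension $3$. A subgroup of $G$ either contains $\sigma$ or lies in $\bmu_m$. So $G$ acts freely outside a set of codimension at least $3$, and Lemma \ref{Lem:log} applies. We also see that $X/\bmu_m\to Y$ is \'etale away from the image of $F$.

The field $k(r_1,r_2,r_3)^{\bmu_m}$ is generated by
$$\rho_1=r_1^m,\qquad \rho_2=r_2/r_1,\qquad \rho_3=r_1r_3 .$$
These have integer values exactly when $(v(r_1),v(r_2),v(r_3))$ lies in the lattice $\Lambda=\ZZ^3+\ZZ\cdot\frac1m(1,1,-1)$. For an integer $b\geq1$ define
$$\varphi(b)\ =\ \min\big\{\,e_1+e_2+e_3\ :\ e\in\Lambda,\ \ e_1,e_2,e_3>0,\ \ me_1\geq b\,\big\}.$$
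In this minimum $e_2+e_3$ is a positive integer, so $\varphi(b)\geq 1+b/m$. If $m\nmid b$, equality is attained at $e=(b/m,\{b/m\},1-\{b/m\})$, where braces denote the fractional part. Thus
\begin{equation}\label{Eq:phi}
\varphi(b)=1+\frac bm\quad\text{if }m\nmid b,\qquad\qquad \varphi(b)=b+2\quad\text{if }m=1.
\end{equation}

\begin{remark}
Here is the idea of the construction. Over the $s$-line, $\sigma$ acts on the variables $y,t_i$ through a subgroup scheme of $\GG_a$ that degenerates from $\ZZ/p$ to $\alpha_p$ as $s^N\to0$. Its action on $x_i$ degenerates in the same way as $u_i\to0$. A valuation lowers its log discrepancy by giving $y$ and the $t_i$ fractional values. We will see that it can do so only if all the $u_i$ vanish to higher order than $s^N$. Since $u_p=r_1^m$, the net cost of this at $o_0$ is $N/m$, a ratio we are free to choose.
\end{remark}

\subsection{Coordinates on the quotient}
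Fix $c\in k$ and an index $j\in\{1,\ldots,p\}$, and set
$$\theta=\frac{x_j}{u_j},\qquad \eta=\frac1{s^Ny}.$$
Then $\sigma\theta=\theta+1$ and $\sigma\eta=\eta+1$. The following functions are therefore invariant under $G$:
$$g=\eta-\theta,\qquad z_i=x_i-u_i\theta\ \ (i\neq j),\qquad q_i=yt_i,$$
$$f_\theta=\theta^p-\theta,\qquad f_\eta=\eta^p-\eta .$$

\begin{lemma}\label{Lem:coord}
Let $f$ be either $f_\theta$ or $f_\eta$. Then $K$ is generated by the $d$ functions
\begin{equation}\label{Eq:coord}
s-c,\quad u_1,\ldots,u_{p-1},\quad \rho_1,\rho_2,\rho_3,\quad z_i\ (i\ne j),\quad q_1,\ldots,q_n,\quad g,\quad f.
\end{equation}
Put $W=u_1\cdots u_{p-1}\cdot u_j\,g\,f/\eta$. Every divisorial valuation $v$ with a center on $Y$ satisfies
\begin{equation}\label{Eq:bound}
a(v)\ \geq\ v(s-c)+v(y)+\sum_{i=1}^n v(t_i)+\sum_{i\neq j}v(z_i)+v(r_1r_2r_3)+v(W),
\end{equation}
with equality if $v$ is monomial in the functions \eqref{Eq:coord}.
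\end{lemma}

{\bf Proof.} Replace $f$ by $\theta$ in the list \eqref{Eq:coord}. The resulting $d$ functions generate $L^{\bmu_m}$, because
$$x_j=u_j\theta,\qquad x_i=z_i+u_i\theta,\qquad y=\frac1{s^N(g+\theta)},\qquad t_i=\frac{q_i}y .$$
The automorphism $\sigma$ adds $1$ to $\theta$ and fixes the other generators. This gives the first claim for $f_\theta$, and hence for $f_\eta=f_\theta+g^p-g$.

Modulo $ds$, the $du_i$ and the $dr_i$, we have
$$dx_j\equiv u_j\,d\theta,\qquad dx_i\equiv dz_i+u_i\,d\theta,\qquad dy\equiv-\frac y\eta\,d\eta,\qquad dt_i\equiv t_i\frac{dq_i}{q_i}-t_i\frac{dy}y .$$
Since $df_\theta=-d\theta$ and $df_\eta=-d\eta$, we have $d\theta\wedge d\eta=-df\wedge dg$ for both choices of $f$. Finally $\bigwedge d\rho_i/\rho_i=m\bigwedge dr_i/r_i$, and $m\neq0$ in $k$. So the function $h$ of Lemma \ref{Lem:log} is a nonzero constant times
$$(s-c)\cdot y\cdot\prod_i t_i\cdot\prod_{i\neq j}z_i\cdot r_1r_2r_3\cdot W,$$
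and that lemma gives \eqref{Eq:bound}. \qed

We now adapt the choices of $j$ and $f$ to the valuation. Suppose the center of $v$ on $X$ lies in $F$. Then $v(\eta)<0$, and
$$U\ =\ \min\{v(u_1),\ldots,v(u_p)\}$$
is a positive integer. Choose $j$ with $v(u_j)=U$. Since $z_i=x_i-(u_i/u_j)x_j$, we have
\begin{equation}\label{Eq:z}
v(z_i)\ \geq\ \min\{v(x_i),v(x_j)\}\ \geq\ 0 .
\end{equation}

\begin{lemma}\label{Lem:cases}
Let $v$, $U$ and $j$ be as above.
\begin{enumerate}
\item Suppose $v(\theta)>v(\eta)$, and take $f=f_\theta$. Then $v(y)\in\ZZ$ and
$$v(W)\ \geq\ v(x_j^p-u_j^{p-1}x_j).$$
\item Suppose $v(\theta)\leq v(\eta)$, and take $f=f_\eta$. Then
$$v(W)\ \geq\ v(u_jg)+(p-1)\big(U+v(\eta)\big),$$
and both $v(u_jg)$ and $U+v(\eta)$ are at least $v(x_j)$.
\end{enumerate}
In both cases $v(W)\geq0$.
\end{lemma}

{\bf Proof.} By the definition of $U$,
$$v(W)\ \geq\ pU+v(g)+v(f)-v(\eta).$$
In case (1) we have $v(\eta)=v(g)$, which is an integer. So $v(y)=-v(\eta)-Nv(s)$ is an integer, and the right side equals $v(u_j^pf_\theta)=v(x_j^p-u_j^{p-1}x_j)$.

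In case (2) we have $v(f_\eta)=p\,v(\eta)$, because $v(\eta)<0$. This gives the stated bound for $v(W)$. Both $v(g)$ and $v(\eta)$ are at least $v(\theta)=v(x_j)-U$, which gives the other two inequalities. \qed

\begin{proposition}\label{Prop:terminal}
The variety $Y$ is $\QQ$-factorial and terminal, and the Cartier index of $K_Y$ at $o_0$ is divisible by $m$. If $H\subset Y$ is the Cartier divisor $s=0$, then $(Y,H)$ is plt.
\end{proposition}

{\bf Proof.} Suppose first that the center of $v$ lies in $F$. By \eqref{Eq:bound} with $c=0$, together with \eqref{Eq:z} and Lemma \ref{Lem:cases},
$$a(v)\ \geq\ v(s)+v(y)+v(r_1r_2r_3).$$
Here $v(s)+v(y)>0$ and $v(r_1)>0$. Either $v(r_2r_3)$ is a positive integer, or $v(r_2)=0$ and $v(r_1)$ is a positive integer. So $v(r_1r_2r_3)\geq1$. It follows that $a(v)>1$ and $a(v)-v(s)\geq1$.

Away from the image of $F$, the variety $Y$ is \'etale locally isomorphic to the toric variety $\bbA^{d-3}\times(\bbA^3/\bmu_m)$, and $H$ corresponds to a coordinate hyperplane of the first factor. This toric variety is given by the positive orthant in the lattice $\ZZ^{d-3}\oplus\Lambda$. Every nonzero lattice point of the orthant, other than the standard basis vectors, has coordinate sum greater than $1$. So the toric variety is terminal. The toric pair is plt, since its boundary is a single invariant prime divisor.

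Every neighborhood of $o_0$ contains the image of a point with $r_1=r_2=r_3=0$ and $u_1\neq0$. The toric description applies at such a point. There $\bmu_m$ acts on the volume form through a faithful character, so $K_Y$ has index $m$. The index at $o_0$ is therefore a multiple of $m$. \qed

\subsection{The minimal log discrepancy}

\begin{proposition}\label{Prop:formula}
Set $\nu=N$ if $c=0$, and $\nu=0$ if $c\neq0$. Then
$$\mld_{o_c}(Y)\ =\ \min\Big\{\ p+n+2+\varphi(1),\quad p+3+\frac{n-2}p+\varphi(\nu+1)\ \Big\}.$$
\end{proposition}

{\bf Proof.} \emph{The lower bound.} Let $v$ have center $o_c$. Then $s-c$ and all the coordinates other than $s$ have positive values. As $o_c\in F$, we may choose $j$ and $f$ as in Lemma \ref{Lem:cases}. The invariant functions $s-c$ and $z_i$ have positive values, by \eqref{Eq:z}, so
\begin{equation}\label{Eq:common}
v(s-c)\geq1,\qquad \sum_{i\neq j}v(z_i)\geq p-1 .
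\end{equation}
Since $yt_i$ is invariant, $v(t_i)\equiv-v(y)\pmod\ZZ$.

Suppose we are in case (1) of Lemma \ref{Lem:cases}. Then $v(y)$ and the $v(t_i)$ are positive integers. The function $x_j^p-u_j^{p-1}x_j$ is invariant and vanishes at $o_c$, so $v(W)\geq1$. Also $v(r_1r_2r_3)\geq\varphi(1)$. Now \eqref{Eq:bound} and \eqref{Eq:common} give
$$a(v)\ \geq\ 1+1+n+(p-1)+\varphi(1)+1\ =\ p+n+2+\varphi(1).$$

Suppose we are in case (2). Let $\alpha\in(0,1]$ be congruent to $-v(y)$ modulo $\ZZ$. The function $y$ lies in $L^{\bmu_m}$, a Galois extension of $K$ of degree $p$. Hence $v(y)\in\frac1p\ZZ$ and $\alpha\geq1/p$. We have
$$v(y)\geq1-\alpha,\qquad v(t_i)\geq\alpha .$$
The number
$$U+v(\eta)\ =\ U-Nv(s)-v(y)$$
is at least $v(x_j)>0$, and it is congruent to $\alpha$ modulo $\ZZ$. So it is at least $\alpha$. In particular $U>Nv(s)\geq\nu$. Hence $m\,v(r_1)=v(u_p)\geq\nu+1$, and
$$v(r_1r_2r_3)\ \geq\ \varphi(\nu+1).$$
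The value $v(u_jg)$ is an integer and is at least $v(x_j)>0$. Therefore $v(W)\geq1+(p-1)\alpha$. Adding up the terms of \eqref{Eq:bound},
\begin{align*}
a(v)\ &\geq\ 1+(1-\alpha)+n\alpha+(p-1)+\varphi(\nu+1)+1+(p-1)\alpha\\
&=\ p+2+(n+p-2)\alpha+\varphi(\nu+1)\\
&\geq\ p+3+\frac{n-2}p+\varphi(\nu+1).
\end{align*}

\emph{The upper bound.} Take $j=1$ and write $b=\nu+1$. We define two valuations, monomial in the functions \eqref{Eq:coord}. For $v_1$ we use $f=f_\theta$, and for $v_2$ we use $f=f_\eta$. Their weights are
$$
\begin{array}{c|cccccc}
 & s-c & u_1,\ldots,u_{p-1} & z_i & q_i & g & f\\ \hline
v_1 & 1 & 1 & 1 & 2 & -b & 1-p\\
v_2 & 1 & b & 1 & 1 & 1-b & 1-pb
\end{array}
$$
and the weights of $\rho_1,\rho_2,\rho_3$ are $me_1$, $e_2-e_1$, $e_1+e_3$. Here $e\in\Lambda$ is a vector computing $\varphi(1)$ for $v_1$, and a vector computing $\varphi(b)$ for $v_2$. Both weight vectors are integral and primitive. In both cases $r_i$ has value $e_i$, and $s^N$ has value $\nu=b-1$.

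From $v_1(f_\theta)=1-p<0$ we get $v_1(\theta)=\frac1p-1$. This exceeds $v_1(g)$, so $v_1(\eta)=-b$. From $v_2(f_\eta)=1-pb<0$ we get $v_2(\eta)=\frac1p-b$. This is less than $v_2(g)$, so $v_2(\theta)=\frac1p-b$. The following values result:
$$
\begin{array}{c|cccc}
 & x_1 & y & t_i & W\\ \hline
v_1 & 1/p & 1 & 1 & 1\\
v_2 & 1/p & 1-1/p & 1/p & 2-1/p
\end{array}
$$
For both valuations each of $u_2,\ldots,u_p$ has value at least that of $u_1$. So $x_i=z_i+(u_i/u_1)x_1$ has positive value for $i\geq 2$. Thus $v_1$ and $v_2$ have center $o_c$. Equality holds for them in \eqref{Eq:bound}, and gives
$$a(v_1)=p+n+2+\varphi(1),\qquad a(v_2)=p+3+\frac{n-2}p+\varphi(b).$$
These match the two lower bounds. \qed

\section{The conjectures}

Fix $d\geq2p+5$ and set $n=d-2p-4\geq1$. Write
$$A\ =\ p+2+\frac{d-6}p\ =\ p+4+\frac{n-2}p,\qquad B\ =\ d-p-1\ =\ p+n+3 .$$
Then $B-A=(n-1)(1-\frac1p)+\frac1p\geq\frac1p$. Suppose $m\nmid N+1$, so that in particular $m\geq2$. Proposition \ref{Prop:formula} and \eqref{Eq:phi} give
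\begin{equation}\label{Eq:values}
\begin{aligned}
\mld_{o_0}(Y)\ &=\ \min\Big\{B+\frac1m,\ \ A+\frac{N+1}m\Big\},\\
\mld_{o_c}(Y)\ &=\ A+\frac1m\qquad (c\neq0).
\end{aligned}
\end{equation}

\subsection{The ascending chain condition and the index}

\begin{theorem}\label{Th:ACC}
Let $k$ be algebraically closed of characteristic $p>0$, and let $d\geq 2p+5$. Let $\lambda$ be a non-integral rational number with denominator prime to $p$, such that $0<\lambda<B-A$. Then there are $d$-dimensional $\QQ$-factorial terminal singularities $o\in Y$ over $k$ with
$$\mld_o(Y)\ =\ A+\lambda$$
and with arbitrarily large Cartier index. Consequently:
\begin{enumerate}
\item the minimal log discrepancies of $d$-dimensional terminal singularities over $k$ are dense in $[A,B]$, and the ACC conjecture fails over $k$;
\item the index conjecture fails over $k$ for terminal singularities.
\end{enumerate}
\end{theorem}

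{\bf Proof.} We can write $\lambda=(N+1)/m$ with $N\geq1$, and with $m$ prime to $p$ and as large as we like. Take $Y=Y(n,m,N)$ and $o=o_0$. By \eqref{Eq:values} the minimal log discrepancy is $A+\lambda$. By Proposition \ref{Prop:terminal}, $Y$ is $\QQ$-factorial and terminal, with index at least $m$ at $o$. The admissible values of $\lambda$ are dense in $[0,B-A]$. \qed

\begin{example}
Take $n=1$ and $m=p(N+1)+1$. Then $\dim Y=2p+5$ and
$$\mld_{o_0}(Y)\ =\ p+4-\frac1{pm},$$
which increases strictly with $N$. In characteristic $2$ we obtain terminal singularities of dimension $9$ with minimal log discrepancies
$$6-\tfrac1{10},\qquad 6-\tfrac1{14},\qquad 6-\tfrac1{18},\qquad\ldots$$
\end{example}

\subsection{Semicontinuity}

\begin{theorem}\label{Th:LSC}
For every $d\geq2p+5$ there is a $d$-dimensional $\QQ$-factorial terminal variety $Y$ over $k$ on whose closed points the function $o\mapsto\mld_o(Y)$ is not lower semicontinuous. In dimension $2p+6$ there is such a variety with $K_Y$ Cartier.
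\end{theorem}

{\bf Proof.} Take $N=1$ and $m>p$ prime to $p$. Then $m\nmid 2$ and $1/m<B-A$, so \eqref{Eq:values} gives
$$\mld_{o_0}(Y)=A+\frac2m,\qquad \mld_{o_c}(Y)=A+\frac1m\quad(c\neq0).$$
The point $o_0$ lies in the closure of $\{o_c: c\neq0\}$. So the set where $\mld\leq A+1/m$ is not closed.

For the second statement take $Y(2,1,1)$. The Jacobian determinant of $\sigma$ is $(1+sy)^{n-2}=1$. So $\omega$ is invariant and $K_Y\sim0$. Proposition \ref{Prop:formula} and \eqref{Eq:phi} give $\mld_{o_0}(Y)=p+7$, and $\mld_{o_c}(Y)=p+6$ for $c\neq0$. \qed

\subsection{Inversion of adjunction}

\begin{theorem}\label{Th:PIA}
For every $d\geq2p+5$ there are a $d$-dimensional $\QQ$-factorial terminal variety $Y$ over $k$, a prime Cartier divisor $H\subset Y$, and a closed point $o\in H$ such that
\begin{enumerate}
\item the pair $(Y,H)$ is plt,
\item the normalization $H'\to H$ is bijective and the different on $H'$ is zero, and
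\item $\mld_o(Y,H)<\mld_o(H')$.
\end{enumerate}
\end{theorem}

{\bf Proof.} Again take $N=1$ and $m>p$ prime to $p$. Let $H$ be the divisor $s=0$ and let $o=o_0$. Statement (1) is part of Proposition \ref{Prop:terminal}.

Let $X_0\cong\bbA^{d-1}$ be the divisor $s=0$ in $X$. The fixed locus of $\sigma$ has codimension $p\geq2$ in $X_0$, so $G$ acts freely on $X_0$ outside a set of codimension at least $2$. The map $X_0/G\to H$ is finite and bijective. It is an isomorphism over the image of the free locus, where $Y$ and $H$ are both smooth. Hence $H'=X_0/G$, and (2) follows.

We apply Lemma \ref{Lem:log} to $X_0$. Let $v$ be a divisorial valuation of $k(H')$ with center $o$, and choose $j$ with $v(u_j)$ minimal. On $X_0$ the functions $y$ and $t_i$ are invariant. As in Lemma \ref{Lem:coord}, the field $k(H')$ is generated by
$$y,\quad t_1,\ldots,t_n,\quad u_1,\ldots,u_{p-1},\quad \rho_1,\rho_2,\rho_3,\quad z_i\ (i\neq j),\quad f_\theta,$$
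and the corresponding function $h$ is a nonzero constant times
$$y\cdot\prod_it_i\cdot\prod_{i\neq j}z_i\cdot r_1r_2r_3\cdot\big(u_1\cdots u_{p-1}\,u_jf_\theta\big).$$
The functions $y$, $t_i$ and $z_i$ have positive integer values. The last factor has value at least $v(x_j^p-u_j^{p-1}x_j)\geq1$. Therefore
$$\mld_o(H')\ \geq\ 1+n+(p-1)+\varphi(1)+1\ =\ B-1+\frac1m .$$
On the other hand, the valuation $v_2$ in the proof of Proposition \ref{Prop:formula} has $v_2(s)=1$, so
$$\mld_o(Y,H)\ \leq\ a(v_2)-1\ =\ A-1+\frac2m .$$
Since $1/m<B-A$, this proves (3). \qed

Theorems \ref{Th:ACC} and \ref{Th:LSC} show that both hypotheses of Shokurov's approach to termination of flips fail in characteristic $p$. They do not produce an infinite sequence of flips. The dimension of our examples grows with $p$, which leaves the following open.

\begin{question}
Do the ACC and LSC conjectures hold in dimension $d$ when $p$ is large compared with $d$? Do they hold for strongly $F$-regular varieties in every positive characteristic?
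\end{question}

\end{document}
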